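# Counting and sampling polyominoes in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a fully polynomial randomized approximation scheme (FPRAS) for the number of polyominoes with $n$ cells. We also generate an exactly uniform polyomino in expected polynomial time, and approximate Klarner's constant within $\varepsilon$ in randomized time polynomial in $1/\varepsilon$. The results are unconditional and hold for site animals, bond animals and lattice trees in every dimension. The proof transfers the dependent-sampling method of Meel and de Colnet from branching programs to objects with a self-avoidance constraint.

## 1. Introduction

A *lattice* is the graph on $\mathbb Z^d$ in which $x$ and $y$ are adjacent when $y-x\in\Sigma$. Here $\Sigma=-\Sigma$ is a finite nonempty set of nonzero vectors. We consider three types of *animal*:

- A **site animal** is a finite nonempty connected set of vertices. Its size is its number of vertices.
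- A **bond animal** is a finite nonempty connected subgraph. Its size is its number of edges plus one.
- A **lattice tree** is an acyclic bond animal.

For a given type, let $a_n$ be the number of animals of size $n$ up to translation. Site animals of the square lattice are the (fixed) *polyominoes*, and those of the cubic lattice are the *polycubes*. The limit $\lambda=\lim a_n^{1/n}$ exists by Klarner's concatenation argument [12]. For polyominoes it is called *Klarner's constant*.

### Previous results

**Counting.** The record enumerations of polyominoes use transfer-matrix algorithms with exponential running time, developed by Jensen [11] and by Barequet and Ben-Shachar [3], among others. Enumeration has recently reached $n=72$ [16]. For general $n$, Bui [5] proved
$$n^{-O(\log n)}\lambda^n\le a_n\le\lambda^n,$$
and Janse van Rensburg [9] had proved such a bound for lattice trees. Even if $\lambda$ were known, this would determine $a_n$ only up to a quasi-polynomial factor.

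**Klarner's constant.** Combining Bui's bound with enumeration approximates $\lambda$ within $\varepsilon$, but not in time polynomial in $1/\varepsilon$. Certified numerical bounds include $\lambda>4.0025$ [4], $\lambda\le4.5238$ [6], and a recently reported $\lambda\le4.29569$ [17].

**Sampling.** Markov chains [10] and sequential Monte Carlo methods [8] are widely used, without polynomial-time guarantees. For example, the recent experiments in [18] choose the mixing time heuristically. For self-avoiding walks, Randall and Sinclair [15] gave counting and sampling algorithms whose polynomial running time depends on a conjecture.

To my knowledge, no polynomial-time algorithm was known for any of the following three tasks, even for polyominoes.

### New results

Throughout, $0<\varepsilon,\delta\le1/2$, and $\tilde O$ hides polylogarithmic factors.

**Theorem 1.** For each of the three types of animal there are randomized algorithms for the following tasks. Their running times are also polynomial in the length of the description of $\Sigma$, so the dimension may be part of the input.

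1. Output a number in $(1\pm\varepsilon)a_n$ with probability at least $1-\delta$, in time polynomial in $n$, $1/\varepsilon$ and $\log(1/\delta)$.
2. Output an exactly uniform animal of size $n$, up to translation, in expected time polynomial in $n$.
3. Output a number in $(1\pm\varepsilon)\lambda$ with probability at least $1-\delta$, in time polynomial in $1/\varepsilon$ and $\log(1/\delta)$.

For polyominoes, task 1 takes time $\tilde O((n^9+n^8\varepsilon^{-2})\log(1/\delta))$ and task 3 takes time $\tilde O(\varepsilon^{-9}\log(1/\delta))$. Parts 1 and 2 also hold for *free* polyominoes, where rotations and reflections are identified.

### Method and credit

An animal can be cut into two smaller animals, which suggests sampling it recursively. If every attempted join uses fresh samples, the cost of failed joins multiplies from level to level.

We use the key idea of Meel and de Colnet's FPRAS for read-once branching programs [13]: keep small pools of samples, reuse them, and accept the resulting dependence. Two samples are correlated only through the shared part of their derivations. A counting inequality then shows that strongly correlated pairs are rare. Their FPRAS for context-free grammars [14] extends this overlap calculation to derivation trees.

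Their counting inequality comes from substitution: any subderivation can replace any other at the same node. This fails for animals, because the substituted piece may collide with the rest. I know of no polynomial-size grammar to which their theorems could be applied.

The new observation is that substitution is unnecessary. It suffices that subderivations can be *deleted* and that the counts are approximately supermultiplicative. The supermultiplicativity may come from an operation unrelated to the derivations. For animals, a depth-first decomposition permits deletion, and Klarner's concatenation gives supermultiplicativity.

The sampler uses two further known ideas: the conditional resampling of particle Gibbs samplers [1, 2], and the conversion of rapid mixing into exact sampling [7]. Everything needed from these works is proved below.

## 2. A general theorem

Let $\Sigma$ be an alphabet of size $s$. A *tree* is either the leaf $\bullet$ or a triple $(\sigma,L,R)$, where $\sigma\in\Sigma$ and $L,R$ are trees. Its size $|T|$ is its number of leaves. A *subtree* consists of a vertex and all its descendants. To *prune* a subtree is to replace it by $\bullet$.

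A nonempty family $\mathcal T$ of trees is *hereditary* if it is closed under taking subtrees and under pruning. Let $\mathcal T_k$ be its set of trees of size $k$, and let $t_k=|\mathcal T_k|$. Then $t_1=1$, and the Catalan bound gives $t_k\le(4s)^{k-1}$.

A *join test* takes $\sigma\in\Sigma$ and $L,R\in\mathcal T$, and decides whether $(\sigma,L,R)\in\mathcal T$.

**Theorem 2.** Let $\mathcal T$ be hereditary, with a deterministic polynomial-time join test. Suppose we are given integers $n\ge2$ and $K\ge1$ such that
$$t_1\le t_2\le\dots\le t_n,\qquad t_it_j\le K\,t_{i+j-1}\quad\text{whenever } i+j-1\le n. \tag{1}$$

**(a)** With probability at least $1-\delta$, we can estimate $t_n$ within a factor $1\pm\varepsilon$ by examining
$$O\!\left(sn^5K^2\left(n\log(n/\delta)+\varepsilon^{-2}\log(1/\delta)\right)\right)$$
triples. Each costs one join test and $\tilde O(n)$ further time.

**(b)** Given one member of $\mathcal T_n$, we can sample within total variation distance $\delta$ of uniform on $\mathcal T_n$ in time polynomial in $n,s,K,\log(1/\delta)$. We can also sample exactly uniformly in expected time polynomial in $n,s,K$.

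Sections 3–5 prove this theorem. Fix
$$N=100nK,\qquad M=1500\,sn^3N^2.$$

## 3. The pool process

### Definition

Let $m\le n$. A *schedule* is a sequence $p_1,\dots,p_m$ of numbers in $\{1,\frac12,\frac14,\dots\}$ such that
$$p_1=1,\qquad p_k\le p_jp_{k-j}\quad(1\le j<k\le m).$$

For each nonempty interval $I\subseteq[m]=\{1,\dots,m\}$, in order of increasing length, we build a *pool* $S_I\subseteq\mathcal T_{|I|}$.

- If $|I|=1$, set $S_I=\{\bullet\}$.
- Otherwise, consider every division of $I$ into a nonempty left interval $I'$ and a nonempty right interval $I''$. Examine every triple $U=(\sigma,L,R)$ with $\sigma\in\Sigma$, $L\in S_{I'}$ and $R\in S_{I''}$. If $U\in\mathcal T$, put it in $S_I$ with probability
$$\frac{p_{|U|}}{p_{|L|}\,p_{|R|}},$$
using an independent coin.

Let $Q$ be the total number of triples examined.

An *item* is a pair $x=(I,U)$ with $|I|\ge2$ and $U\in\mathcal T_{|I|}$. Write $|x|=|I|$. Each item is examined at most once. For the analysis, we may therefore assume that every item has its own coin, tossed in advance.

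Given an item $(I,U)$, number the leaves of $U$ from left to right by the elements of $I$. Each internal vertex of $U$ then defines an item, consisting of its interval of leaves and its subtree. Let $D(I,U)$ be the set of these $|I|-1$ distinct items.

By induction, $U\in S_I$ if and only if all coins in $D(I,U)$ succeed. The product of their success probabilities telescopes, so
$$\Pr[U\in S_I]=p_{|I|}. \tag{2}$$

Call a set $W$ of items *closed* if $D(x)\subseteq W$ for every $x\in W$. Each $D(x)$ is closed, as are unions and intersections of closed sets. Write $\Pr_W$ and $\mathbb E_W$ for the process in which all coins in $W$ are forced to succeed. Since the coins are independent, this is the same as conditioning on their success.

### Bounding the dependence

The next lemma replaces the substitution argument of [13, 14].

**Lemma 3.** Let $I$ have length $k\ge2$. Let $F$ be a set of items whose intervals are pairwise disjoint and contained in $I$. Then
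$$\#\{U\in\mathcal T_k:F\subseteq D(I,U)\}\le t_k\prod_{x\in F}\frac K{t_{|x|}}.$$

*Proof.* Given such a $U$, prune all the subtrees specified by $F$. The result lies in $\mathcal T_{k'}$, where $k'=k-\sum_{x\in F}(|x|-1)$.

This map is injective. The intervals in $F$ determine which leaves of the pruned tree are new, and $F$ specifies the subtree to restore at each of them. So the count is at most $t_{k'}$. Applying (1) once for each member of $F$ gives
$$t_{k'}\prod_{x\in F}t_{|x|}\le K^{|F|}t_k.\qquad∎$$

Call an entry $p_k$ of a schedule

- *dense* if $p_k=1$ or $p_kt_k\ge N$;
- *affordable* if $p_kt_k\le8N$.

A schedule is *good* if all its entries are dense and affordable.

**Lemma 4.** Suppose all entries of the schedule are dense. If $W$ is closed and $|W|\le2n$, then every interval $I$ of length $k$ satisfies
$$\mathbb E_W|S_I|\le1.05\,p_kt_k.$$

*Proof.* The case $k=1$ is trivial. Otherwise fix $U\in\mathcal T_k$.

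The set $D(I,U)\cap W$ is closed. It is therefore the disjoint union of the sets $D(x)$, where $x$ ranges over those of its members that have no proper ancestor in the set. These maximal members have disjoint intervals. Let $F(U)$ consist of the maximal members $x$ with $p_{|x|}<1$.

The success probabilities in $D(x)$ have product $p_{|x|}$. Forcing the coins in $W$ removes exactly these factors from (2), so
$$\Pr_W[U\in S_I]=p_k\prod_{x\in F(U)}\frac1{p_{|x|}}.$$

Now group the trees $U$ by the value of $F(U)$. By density, each $x\in F(U)$ has $p_{|x|}t_{|x|}\ge N$. By Lemma 3, the trees with $F(U)=F$ contribute at most
$$p_kt_k\prod_{x\in F}\frac K{p_{|x|}t_{|x|}}\le p_kt_k\left(\frac KN\right)^{|F|}$$
to the expectation. Summing over $F\subseteq W$ gives
$$\mathbb E_W|S_I|\le p_kt_k(1+K/N)^{2n}\le e^{0.02}p_kt_k\le1.05\,p_kt_k.\qquad∎$$

**Lemma 5.** Let $m\ge2$. Suppose $p_1,\dots,p_m$ are dense and $p_1,\dots,p_{m-1}$ are affordable. Put $S=S_{[m]}$ and $\mu=p_mt_m$. Then

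1. $\mathbb E|S|=\mu$ and $\operatorname{Var}|S|\le\mu^2/20$;
2. $\mathbb E_WQ\le M/20$ for every closed $W$ with $|W|\le2n$, including $W=\emptyset$.

*Proof.* The mean follows from (2). By Lemma 4,
$$\mathbb E|S|^2=\sum_{U\in\mathcal T_m}p_m\,\mathbb E_{D([m],U)}|S|\le1.05\,\mu^2,$$
which gives the variance bound.

For part 2, write $Q=s\sum|S_{I'}||S_{I''}|$, where the sum is over at most $n^3$ pairs of adjacent disjoint intervals. Pools on disjoint intervals depend on disjoint sets of coins, so they are independent under $\Pr_W$. Lemma 4 and affordability give
$$\mathbb E_WQ\le sn^3(1.05\cdot8N)^2\le M/20.\qquad∎$$

## 4. Counting

A good schedule depends on the unknown numbers $t_k$. We learn it one entry at a time, using fresh randomness at each stage.

**Lemma 6.** Let $2\le k\le n$, let $p_1,\dots,p_{k-1}$ be a good schedule, and put
$$q=\min_{1\le j<k}p_jp_{k-j}.$$
Then $q$ is dense as a $k$-th entry. Moreover, we can estimate $t_k$ within a factor $1\pm\varepsilon$, with failure probability at most $\delta$, by examining $O(M\varepsilon^{-2}\log(1/\delta))$ triples.

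*Proof.* Write $q=p_jp_{k-j}$. There are three cases.

- If both factors equal $1$, then $q=1$.
- If exactly one is less than $1$, say $p_j$, then $qt_k\ge p_jt_j\ge N$.
- If both are less than $1$, then (1) gives
$$qt_k\ge qt_{k-1}\ge\frac{(p_jt_j)(p_{k-j}t_{k-j})}K\ge\frac{N^2}K\ge N.$$

So $q$ is dense, and Lemma 5 applies to the schedule $p_1,\dots,p_{k-1},q$.

A *trial* makes $J=\lceil\varepsilon^{-2}\rceil$ independent runs with this schedule and returns the average of $|S_{[k]}|/q$. If it would examine more than $JM$ triples in total, it stops and returns $0$.

By Chebyshev's inequality, the average without the stopping rule lies outside $(1\pm\varepsilon)t_k$ with probability at most $1/20$. By Markov's inequality, the trial is stopped with probability at most $1/20$. So a trial succeeds with probability at least $9/10$. Return the median of $O(\log(1/\delta))$ independent trials and apply Hoeffding's inequality. ∎

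**Calibration.** Set $p_1=1$. For $k=2,\dots,n$:

1. Run the procedure of Lemma 6 with accuracy $1/2$ and failure probability $\delta/(2n)$. Let $\hat t_k$ be the point of $[1,(4s)^k]$ nearest to its output.
2. Let $y$ be the integer power of $2$ in $[2N/\hat t_k,\,4N/\hat t_k)$.
3. Set $p_k=\min(q,y)$, with $q$ as in Lemma 6.

Suppose the earlier entries form a good schedule and $\hat t_k\in[t_k/2,3t_k/2]$. Then $N\le yt_k\le8N$. Since $q$ is dense, $p_k$ is both dense and affordable. By induction and a union bound, with probability at least $1-\delta/2$ the final schedule is good and every $\hat t_k$ is within a factor $2$ of $t_k$.

The running time is bounded even when an estimate is wrong. Calibration always produces a schedule, and the stopping rule always limits it to $O(Mn\log(n/\delta))$ triples. Induction also gives $p_k\ge(4s)^{-k}$ in every execution. Hence each coin can be tossed exactly with at most $n\log_2(4s)$ fair bits.

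**Proof of Theorem 2(a).** Calibrate. Then apply Lemma 6 with $k=n$, accuracy $\varepsilon$ and failure probability $\delta/2$. The stated bound follows from $M=O(sn^5K^2)$. ∎

## 5. Sampling

Define a Markov chain on $\mathcal T_n$. One step from $T$ is as follows.

1. Calibrate afresh with $\delta=1/2$. This does not depend on $T$.
2. Run the pool process with $m=n$, forcing the coins in $D([n],T)$ to succeed. If it would examine more than $M$ triples, stop and stay at $T$.
3. Otherwise let $S=S_{[n]}$, which contains $T$. Let $z(S)$ be the least power of $2$ that is at least $|S|$. Choose $i$ uniformly from $[z(S)]$. Move to the $i$-th member of $S$ if $i\le|S|$, and otherwise stay at $T$.

A step takes polynomial time in the worst case and uses only fair bits. Let $P$ be the transition matrix.

**Lemma 7.** The matrix $P$ is symmetric, and every entry is at least $1/(20t_n)$.

*Proof.* Fix the schedule produced in step 1, and define
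$$G(T,T')=\frac1{p_n}\,\mathbb E\left[\frac{\mathbf 1\{T,T'\in S,\ Q\le M\}}{z(S)}\right].$$
The expectation refers to the pool process with no forcing and no stopping.

Step 2 conditions on the event $T\in S$, which has probability $p_n$. Thus, for this schedule, the transition probability equals $G(T,T')$ when $T\ne T'$, and is at least $G(T,T)$ when $T=T'$. Since $G$ is symmetric for every schedule, $P$ is symmetric.

Now suppose the schedule is good. Put $\mu=p_nt_n$ and $W=D([n],T)\cup D([n],T')$. This set is closed and has at most $2n$ members. The event $T,T'\in S$ says that all coins in $W$ succeed, so it has probability at least $p_n^2$.

Lemmas 4 and 5, with Markov's inequality, give
$$\Pr_W[|S|>3\mu]\le0.35,\qquad\Pr_W[Q>M]\le0.05.$$
So with $\Pr_W$-probability at least $0.6$, both $Q\le M$ and $z(S)\le6\mu$. Therefore
$$G(T,T')\ge\frac1{p_n}\cdot p_n^2\cdot\frac{0.6}{6\mu}=\frac1{10t_n}.$$
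The schedule is good with probability at least $1/2$, which proves the lemma. ∎

**Proof of Theorem 2(b).** Let $\Pi$ be the matrix with all entries $1/t_n$. By Lemma 7, $P=\frac1{20}\Pi+\frac{19}{20}P'$ for a doubly stochastic matrix $P'$. Since $\Pi P'=P'\Pi=\Pi^2=\Pi$,
$$P^\ell=(1-\gamma)\Pi+\gamma(P')^\ell,\qquad\gamma=(19/20)^\ell. \tag{3}$$
Thus $O(\log(1/\delta))$ steps from the given tree reach total variation distance at most $\delta$ from uniform.

For exact sampling we remove the remaining error, following the approach of [7]. Let $\nu$ be the distribution after $\ell$ steps. For a positive integer $g$ chosen below, put
$$\eta=2^{-g},\qquad\ell=14\left(g+\lceil n\log_2(4s)\rceil\right).$$
Since $(19/20)^{14}<1/2$, we have $\gamma\le\eta/t_n$. By (3), $\nu(T)\le(1+\eta)/t_n$ for every $T$. Hence
$$\rho(T)=\frac{1/t_n-(1-\eta)\nu(T)}\eta$$
is a probability distribution.

With probability $1-\eta$, run the chain for $\ell$ steps. With probability $\eta$, compute $\rho$ by brute force and sample from it. The output distribution is $(1-\eta)\nu+\eta\rho$, which is exactly uniform.

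It remains to choose $g$. We can list $\mathcal T_n$ and compute $P$ exactly by running one step from every state on every string of random bits. This takes time $2^{\operatorname{poly}(n,s,K)}$. Computing $\nu$ and $\rho$ in rational arithmetic, and sampling from $\rho$, therefore takes expected time at most $2^b\ell^{O(1)}$. Here $b$ is an explicit polynomial bound that does not depend on $g$ or $\ell$. Take $g=b$. Then $\ell$ is polynomial, and the brute-force branch contributes only $\ell^{O(1)}$ to the expected time. ∎

## 6. Animals form a hereditary family

Fix an order on the step set $\Sigma$. An animal is *rooted* if it contains the vertex $0$. Rooted animals are not identified under translation. A translation class of animals with $v$ vertices contains exactly $v$ rooted animals.

### The encoding

Every rooted animal $A$ of size at least $2$ has a *split* $(e,B,C)$, defined as follows.

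**Site animals.** Let $e$ be the first element of $\Sigma$ that lies in $A$. Let $H$ be the component of $A\setminus\{0\}$ containing $e$. Put $B=A\setminus H$, and let $C$ be the translate of $H$ by $-e$. Then
$$A=B\cup(e+C). \tag{4}$$

**Bond animals and lattice trees.** Let $e$ be the first element of $\Sigma$ for which $\{0,e\}$ is an edge of $A$. Let $H$ be the component containing $e$ after the vertex $0$ is deleted. Let $B$ consist of $0$ and all edges of $A$ other than $\{0,e\}$ and the edges of $H$, together with their endpoints. Let $C$ be the translate of $H$ by $-e$. Then
$$A=B\cup\{\text{the edge }\{0,e\}\}\cup(e+C). \tag{5}$$
In a bond animal, $B$ and $H$ may share vertices. Such a vertex meets $B$ only in an edge to $0$.

In all cases $B$ is connected, because every other component left by deleting $0$ is attached to $0$. So $B$ and $C$ are rooted animals of the same type as $A$, and their sizes sum to the size of $A$. Define
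$$\tau(\{0\})=\bullet,\qquad\tau(A)=(e,\tau(B),\tau(C)).$$
This map preserves size, and it is injective by (4) and (5). Let $\mathcal T$ be its image.

**Lemma 8.** The family $\mathcal T$ is hereditary and has a polynomial-time join test. On a fixed lattice, the test takes time $\tilde O(n)$ for trees of size at most $n$.

*Proof.* Closure under subtrees follows from the recursive definition.

For pruning, we first show that splits survive shrinking. Let $A$ have split $(e,B,C)$, and let $B'\subseteq B$ and $C'\subseteq C$ be rooted animals. Form $A'$ from $(e,B',C')$ by (4) or (5). Then $A'\subseteq A$ is a rooted animal of the same type. We claim that its split is $(e,B',C')$.

The step $e$ is still present and no earlier step has been added, so $e$ is still first. Also, $e+C'$ is connected, contains $e$, and lies in $H$. For site animals, no vertex of $B'\setminus\{0\}$ lies in $H$ or is adjacent to it. For bond animals and lattice trees, every edge of $B'$ that avoids $0$ is vertex-disjoint from $H$. In either case, the component containing $e$ after deleting $0$ from $A'$ is exactly $e+C'$. What remains is $B'$. This proves the claim.

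We now show by induction on size that pruning a subtree of $\tau(A)$ gives $\tau(A')$ for some rooted animal $A'\subseteq A$. Pruning at the root gives $\tau(\{0\})$. Any other pruning takes place inside $\tau(B)$ or $\tau(C)$. Apply the induction hypothesis there, and then apply the claim.

For the join test on $(e,L,R)$, decode $L$ and $R$ to animals $B$ and $C$. Form $A$ by (4) or (5), and check that it has the required type and has split $(e,B,C)$. Decoding takes one traversal of each tree, adding a vertex's label to the current position on moving to its right child. The check requires only sorting and graph search. ∎

### Supermultiplicativity

The following is a form of Klarner's concatenation argument [12].

**Lemma 9.** For all $i,j\ge1$ we have $a_ia_j\le a_{i+j-1}$. Moreover, (1) holds with $K=n$.

*Proof.* Order $\mathbb Z^d$ lexicographically. Given animals $A$ and $B$ of sizes $i$ and $j$, translate them so that the greatest vertex of $A$ and the least vertex of $B$ coincide at a point $z$. They share only this vertex. Their union $A*B$ is therefore an animal of the same type and of size $i+j-1$.

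For fixed $i$ and $j$, this map is injective on pairs of translation classes. For site animals, $z$ is the $i$-th vertex of the union. For the other types, $z$ is the least vertex such that $i-1$ edges have both endpoints at or before it. Once $z$ is known, $A$ is the part at or before $z$, and $B$ is the part at or after $z$. This proves the first assertion.

Write $v(A)$ for the number of vertices of $A$, which is at most its size. Then $t_k=\sum v(A)$, summed over translation classes of size $k$. If $i+j-1\le n$, then
$$v(A)v(B)\le n\,v(A*B).$$
Summing and using injectivity gives $t_it_j\le n\,t_{i+j-1}$.

Finally, concatenation with a fixed animal of size $2$ is injective and increases $v$. Hence $t_k\le t_{k+1}$. ∎

### Proof of Theorem 1, parts 1 and 2

By Lemmas 8 and 9, Theorem 2 applies with $K=n$. A straight line of $n$ vertices supplies the starting state for sampling.

For site animals and lattice trees, $t_n=na_n$, and a uniform rooted animal has a uniform translation class. This proves both parts for these types. On a fixed lattice, $M=O(n^7)$ and each triple costs $\tilde O(n)$, which gives the stated running time.

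For bond animals and free polyominoes, let $X$ be the set of classes to be counted. Let $f(T)$ be the number of rooted animals in the class encoded by $T$. For a bond animal, this is its number of vertices. For a free polyomino, it is $n$ times the number of distinct translation classes among its eight images under the symmetries of the square. In both cases $f$ is computable in polynomial time and $1\le f\le8n$.

To sample from $X$, draw a uniform $T\in\mathcal T_n$ and accept its class with probability $1/f(T)$. The accepted class is uniform, and the expected number of attempts is at most $8n$.

To count, use
$$|X|=t_n\,\mathbb E[1/f(T)]$$
for uniform $T$. By Hoeffding's inequality, $r=O(n^2\varepsilon^{-2}\log(1/\delta))$ independent samples estimate the expectation within a factor $1\pm\varepsilon/3$, with failure probability at most $\delta/3$. Drawing each sample within total variation distance $\delta/(3r)$ takes worst-case polynomial time and adds at most $\delta/3$ to the failure probability. Multiply by an estimate of $t_n$ with accuracy $\varepsilon/3$ and failure probability $\delta/3$. ∎

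## 7. The growth constant

By Lemma 9, the sequence $(a_{k+1})_{k\ge1}$ is supermultiplicative. Fekete's lemma and the inequalities $a_k\le t_k\le ka_k$ give
$$\lambda=\sup_{k\ge2}a_k^{1/(k-1)}=\lim_{k\to\infty}t_k^{1/k}. \tag{6}$$

We need an effective rate of convergence. The results of [5, 9] would suffice for polyominoes and for hypercubic lattice trees. The following argument, which also cuts trees into pieces, covers all our cases.

**Lemma 10.** For an integer $h\ge2$, let $\theta=\max_{h<k\le2h}t_k^{1/(k-1)}$. Then
$$(2h)^{-1/h}\,\theta\le\lambda\le(6h^2)^{1/h}\,\theta.$$

*Proof.* For $h<k\le2h$, (6) gives $t_k\le2h\lambda^{k-1}$. This proves the first inequality.

For the second, take $T\in\mathcal T_m$. While the current tree has more than $h$ leaves, choose a minimal subtree with more than $h$ leaves, record it as a *piece*, and prune it. By minimality each piece has at most $2h$ leaves, and by heredity it belongs to $\mathcal T$. The final *remainder* has at most $h$ leaves.

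If the pieces have sizes $k_1,\dots,k_r$, then $\sum(k_i-1)\le m$. In particular $r\le m/h$.

List the pieces according to the preorder of their roots in $T$. The tree $T$ is determined by the remainder, this list, and the set of preorder positions of those roots. To recover it, graft the pieces back in the listed order. When a piece is due, its root and all vertices preceding it in $T$ are already present. Its position therefore identifies the leaf at which to graft.

For each $r$, we count these data.

- The number of remainders is at most a constant $c$ independent of $m$.
- The number of position sets is at most $\binom{2m}r\le(6h)^{m/h}$.
- The number of size sequences is at most $h^r\le h^{m/h}$.
- For each size sequence, the number of lists is at most $\prod_it_{k_i}\le\theta^m$.

Thus $t_m\le c(m+1)(6h^2)^{m/h}\theta^m$. Take $m$-th roots and use (6). ∎

**Proof of Theorem 1, part 3.** Choose $h=O(\varepsilon^{-1}\log(1/\varepsilon))$ with $\ln(12h^2)/h\le\varepsilon/4$. Run calibration with $n=K=2h$. With probability at least $1-\delta$, each $\hat t_k$ is within a factor $2$ of $t_k$. In that event, Lemma 10 shows that
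$$\hat\lambda=\max_{h<k\le2h}\hat t_k^{\,1/(k-1)}$$
satisfies
$$|\ln(\hat\lambda/\lambda)|\le\frac{\ln(12h^2)}h\le\frac\varepsilon4.$$
Output $\hat\lambda$ to relative precision $\varepsilon/4$. The time is polynomial, and on a fixed lattice it is $\tilde O(h^9\log(1/\delta))$. ∎

## 8. Scope

The exponents have not been optimized, and no new numerical bound on $\lambda$ is claimed. The results do not give exact counting or deterministic approximation in polynomial time. They also do not settle the case of self-avoiding walks, where inequality (1) with polynomial $K$ is essentially the conjecture assumed in [15].
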